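# Self-similar blow-up for the supercritical heat equation in three and four dimensions: uniqueness, hyperbolicity and Morse indices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on the positive radial backward self-similar profiles of $u_t=\Delta u+u^p$. First, in dimensions three and four we determine all profiles, for every supercritical $p$: besides the constant, there is exactly one for each number $k\ge2$ of intersections with the singular steady state. Second, each nonconstant profile is hyperbolic among radial functions and has radial Morse index $k$. Third, in every dimension $N\geq3$ and for all supercritical $p$ up to the Joseph–Lundgren exponent, the profile with two intersections is unique and hyperbolic. The proofs rest on the transversality of a shooting curve, which we obtain from explicit barriers for a Riccati equation.

## 1 Introduction

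We consider the semilinear heat equation
$$u_t=\Delta u+u^p\quad\text{in }\mathbb R^N,\qquad N\ge3,\quad p>p_S:=\frac{N+2}{N-2}.\tag{1.1}$$
The function $u=(T-t)^{-1/(p-1)}w(|x|/\sqrt{T-t})$ solves (1.1) if and only if
$$w_{rr}+\Big(\frac{N-1}{r}-\frac r2\Big)w_r-\frac{w}{p-1}+w^p=0,\qquad w_r(0)=0.\tag{1.2}$$
We call a positive solution $w\in C^2[0,\infty)$ of (1.2) a *profile*. Profiles describe the local shape of radial type I singularities; see [12, 13, 18]. We ask how many there are and how unstable they are.

Put
$$\alpha:=\frac2{p-1},\qquad B:=N-2-\alpha,\qquad b:=B-\alpha>0.$$
The differential equation in (1.2) has the constant solution $\kappa:=(p-1)^{-1/(p-1)}$ and the singular solution $w_*:=(\alpha B)^{1/(p-1)}r^{-\alpha}$. The *intersection number* $k$ of a profile is the number of zeros of $w-w_*$. The Joseph–Lundgren exponent is $p_{JL}:=1+4/(N-4-2\sqrt{N-1})$ for $N\ge11$, and $p_{JL}:=\infty$ otherwise. For $p>p_S$,
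$$p\le p_{JL}\iff H_*:=(2+\alpha)B\ \ge\ h:=(N-2)^2/4.\tag{1.3}$$

For $p\le p_S$ the only profile is $\kappa$ [6]. For $p_S<p<p_{JL}$, Troy [19], Lepin [10] and Budd and Qi [2] found infinitely many by shooting, and Naito and Senba [15] treated profiles that lie above $w_*$ at infinity. Nonconstant profiles still exist for $p_{JL}\le p<1+6/(N-10)$ [11], and they do not exist for larger $p$ [14]. For numerical work see [16].

Much less is known about upper bounds on their number. Poláčik and Quittner [17] proved that profiles are isolated, so there are at most countably many. For $N=3$, Collot, Raphaël and Szeftel [3] constructed a locally unique profile for each sufficiently large $k$, counted its unstable directions, and proved finite-codimensional stability. They point out that their perturbative method does not reach the first profile. To our knowledge, it has remained open whether $k$ determines the profile, and whether all nonconstant profiles are nondegenerate. We settle both questions, within the radial class, in dimensions three and four.

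**Theorem 1.1. Classification of Profiles.** *Let $N\in\{3,4\}$ and $p>p_S$. For each integer $k\ge2$ there is exactly one profile $w_k$ with intersection number $k$. The only other profile is $\kappa$. Moreover,*
$$\kappa<w_2(0)<w_3(0)<\cdots,\qquad \lim_{k\to\infty}w_k(0)=\infty,$$
*and each $w_k(0)$ depends continuously on $p\in(p_S,\infty)$.*

To describe stability, let $\omega:=r^{N-1}e^{-r^2/4}$. On $L^2_\omega:=L^2((0,\infty),\omega\,dr)$ consider the radial linearization
$$A_w:=-\partial_r^2-\Big(\frac{N-1}{r}-\frac r2\Big)\partial_r+\frac1{p-1}-pw^{p-1},$$
with form domain $H^1_\omega$. It is self-adjoint with compact resolvent, and its eigenvalues $\lambda_1<\lambda_2<\cdots$ are simple. We call $w$ *hyperbolic* if $0$ is not an eigenvalue. The *Morse index* is the number of negative eigenvalues. If $w$ is nonconstant, a shift of the blow-up time $T$ produces the eigenfunction $\alpha w+rw_r$ with eigenvalue $-1$. The difficulty is to exclude eigenvalues in $(-1,0]$.

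**Theorem 1.2. Morse Indices.** *Let $N\in\{3,4\}$ and $p>p_S$. The eigenvalues of $A_{w_k}$ satisfy*
$$\lambda_1<\dots<\lambda_k=-1<0<\lambda_{k+1}.\tag{1.4}$$
*In particular, $w_k$ is hyperbolic with Morse index $k$.*

For the first nonconstant profile we need no restriction on the dimension.

**Theorem 1.3. The First Profile in All Dimensions.** *Let $N\ge3$ and $p_S<p\le p_{JL}$, $p<\infty$. There is exactly one profile with intersection number two. It satisfies (1.4) with $k=2$.*

Thus $w_2$ has exactly one unstable radial direction besides the shift of $T$. We make no claim about $k\ge3$ when $N\ge5$, about $p>p_{JL}$, or about nonradial perturbations.

Our strategy is taken from the study of Ginzburg–Landau vortices by Dai and Lappicy [4]. There one desingularizes the origin, follows the shooting curve that emanates from it, and reads off hyperbolicity and the number of equilibria from the monotonicity and transversality of that curve. We use this scheme but none of the statements of [4]. Their nonlinearity is odd and softens with the amplitude. Ours softens below $w_*$ and stiffens above it, so monotonicity needs a different argument. It has three ingredients.

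1. A Wronskian measures the angle between the shooting curve and the orbit. It is controlled by a Riccati equation whose right-hand side factorizes; see (3.7).
2. One factor is a perfect square at the Hardy constant $h$. This is where $p\le p_{JL}$ enters.
3. Explicit barriers carry the resulting bound through a full oscillation around $w_*$, whatever its amplitude.

Deducing a spectral gap from a monotonicity property of the potential is in the spirit of the level-ordering theorems of Grosse and Martin [7].

Section 2 derives the theorems from two lemmas, on the shape of profiles and on hyperbolicity. Section 3 proves these lemmas.

## 2 Proof of Theorems

Let $w(\cdot,a)$ solve (1.2) with $w(0)=a>0$. Where $w>0$ we use the variables
$$\tau:=\log r,\quad \sigma:=\frac{r^2}2,\quad P:=b-\sigma,\quad z:=1+\frac{rw_r}{\alpha w},\quad Z:=\frac{r^2w^{p-1}}{\alpha},\quad \xi:=B-Z.$$
A prime denotes $d/d\tau$. Equation (1.2) becomes
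$$z'=\xi-Pz-\alpha z^2,\qquad Z'=2zZ,\qquad \sigma'=2\sigma,\tag{2.1}$$
with $(z,Z,\sigma)\to(1,0,0)$ as $\tau\to-\infty$. Note that $Z/\sigma=(w/\kappa)^{p-1}$, and that the zeros of $\xi$ are the intersections with $w_*$. The invariant line $z=\xi=0$ is $w_*$ itself. Hence all zeros of $z$ and of $\xi$ are simple.

We use the known behavior at infinity; see [17, Lemmas 2.1 and 3.2], which build on [13, 14]. For each nonconstant profile there is an $\ell>0$ such that
$$r^\alpha w\to\ell,\qquad rw_r/w=-\alpha+2(\ell^{p-1}-\alpha B)r^{-2}+o(r^{-2}),$$
and $w_*$ is the only solution with this behavior and $\ell^{p-1}=\alpha B$. In our variables,
$$Z\to Z_\infty\in(0,\infty)\setminus\{B\},\qquad \sigma z\to Z_\infty-B\qquad\text{as }\tau\to\infty.\tag{2.2}$$
In particular $z\to0$, and $z$, $z'$, $Z$ are bounded on $\mathbb R$.

We call the components of $\{z\ne0\}$ *laps*. A lap is *rising* if $z>0$ on it, and *falling* otherwise. The first lap is rising.

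**Lemma 2.1. Shape of Profiles.** *Let $w$ be a nonconstant profile with intersection number $k$.*

*(a) We have $w(0)>\kappa$ and $w_r<0$ on $(0,\infty)$; that is, $z<1$.*

*(b) There are exactly $k$ laps, and $\xi$ changes sign once in each.*

*(c) If $z>0$ and $z'\ge0$ at some point, then $\sigma<Z$ there. On a rising lap, $z'$ can only change sign from positive to negative. On the first lap, $z'<0$.*

*(d) We have $k\ge2$.*

We call a nonconstant profile *admissible* in either of the following cases:

- **(I)** $N\in\{3,4\}$;
- **(II)** $k=2$ and $p\le p_{JL}$.

**Lemma 2.2. Hyperbolicity.** *Let $w=w(\cdot,a)$ be an admissible profile with intersection number $k$, and let $\varphi:=\partial_a\log w$. Then $\varphi$ has exactly $k$ zeros, $w\varphi\notin H^1_\omega$, and*
$$(-1)^k\varphi'>(-1)^k\varphi>0\qquad\text{for all large }\tau.\tag{2.3}$$

### 2.1 Classification of profiles

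For $a>\kappa$ we have $w_{rr}(0)<0$. Let $(0,R(a))$ be the maximal interval on which $w>0$ and $w_r<0$. Let $\nu(a)$ be the number of zeros of $z$ on this interval.

By Lemma 2.1, the nonconstant profiles are exactly the solutions with $R(a)=\infty$, and for them $\nu(a)=k-1$. If $R(a)<\infty$, there are two possibilities at $r=R(a)$:

- $w=0$ and $w_r<0$, so that $z\to-\infty$;
- $w>0$, $w_r=0$ and $w_{rr}>0$, so that $z\to1$.

In the second case $w_{rr}\neq0$, since otherwise $w\equiv\kappa$. Both exits are transverse, and the zeros of $z$ are simple. Therefore the set $\{R<\infty\}$ is open and $\nu$ is locally constant on it, jointly in $(a,p)$.

**Lemma 2.3. Ends of the Shooting Range.** *Let $\sigma_0:=b+1+2B$.*

*(a) If $z=0$ and $z'<0$ at a point with $\sigma\ge\sigma_0$, then $z$ has no later zero.*

*(b) We have $\nu(a)\le1$ for $a$ close to $\kappa$.*

*(c) If $p<p_{JL}$, then $\nu(a)\to\infty$ as $a\to\infty$.*

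**Proof.** (a) The orbit enters the region $\{z<0,\ \xi+z<0\}$. On the boundary part $z=0$, $\xi<0$ we have $z'<0$. On the boundary part $\xi=-z>0$ we have $Z<B$, and so
$$(\xi+z)'=|z|\,(2Z+1+P-\alpha|z|)<0.$$
The corner $z=\xi=0$ is invariant and cannot be reached. Hence the orbit stays in the region.

(b) As $a\searrow\kappa$, $w\to\kappa$ in $C^1_{\rm loc}$. So $z>0$ for $\sigma\le\sigma_0$, and (a) applies to the first zero of $z$.

(c) The rescalings $a^{-1}w(a^{-1/\alpha}\,\cdot\,,a)$ converge in $C^2_{\rm loc}$ to the radial solution of $\Delta U+U^p=0$, $U(0)=1$. This solution is positive, has $U_r<0$, and crosses $w_*$ infinitely often [9]. Thus $\alpha U+rU_r$ changes sign infinitely often. ∎

Transversality forces $\nu$ to increase at every admissible profile.

**Lemma 2.4. Crossing.** *Let $w(\cdot,a_0)$ be an admissible profile with intersection number $k$. For $a\ne a_0$ close to $a_0$ we have $R(a)<\infty$. Moreover, $\nu(a)=k-1$ if $a<a_0$, and $\nu(a)=k$ if $a>a_0$.*

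**Proof.** Let $(z_0,Z_0)$ and $(z,Z)$ belong to $a_0$ and $a$. Put $\eta:=\frac12\log(Z/Z_0)$. By (2.1),
$$\eta'=z-z_0,\qquad \eta''=\big(\sigma-b-\alpha(z+z_0)\big)\eta'-Z_0(e^{2\eta}-1).$$
Fix $\tau_1$ so large that on $[\tau_1,\infty)$ we have (2.3), $0<|z_0|<1$, $\sigma\ge\sigma_0$, and
$$\sigma-b-2\alpha-2e^4\sup Z_0\ge2.$$

For $a$ close to $a_0$, the function $z$ has exactly $k-1$ zeros before $\tau_1$, and it has the sign $(-1)^{k-1}$ of $z_0$ at $\tau_1$. At $\tau_1$ we also have
$$(\eta,\eta')=\alpha^{-1}(a-a_0)(\varphi,\varphi')+o(|a-a_0|).$$
So $(\eta,\eta')$ lies in the cone $0<\epsilon\eta<\epsilon\eta'$, where $\epsilon:=(-1)^k\operatorname{sign}(a-a_0)$.

For $r<R(a)$ we have $z<1$. In the cone this gives $\eta<2$, hence $|e^{2\eta}-1|\le2e^4|\eta'|$ and $\eta''/\eta'\ge2$. Thus the cone is invariant and $|\eta'|$ increases. By (2.2), $w(\cdot,a)$ is not a profile, so $R(a)<\infty$. If $\epsilon=1$, then $z>z_0>-1$ and the exit is $z\to1$. If $\epsilon=-1$, then $z<z_0<1$ and the exit is $z\to-\infty$.

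If $a<a_0$, then $z-z_0$ has the sign of $z_0$, so $z$ has no zero after $\tau_1$. If $a>a_0$, then $z$ changes sign an odd number of times after $\tau_1$. By Lemma 2.3(a) this number is one. ∎

**Proof of Theorem 1.1.** All nonconstant profiles are admissible. By Lemma 2.4, $\nu$ is locally nondecreasing, hence nondecreasing on $(\kappa,\infty)$. It jumps exactly at the profiles, and it jumps from $k-1$ to $k$ at a profile with intersection number $k$. By Lemma 2.3, $\nu$ starts at a value at most one and is unbounded. So for each $k\ge2$ the jump from $k-1$ to $k$ occurs exactly once.

Lemma 2.1(d) excludes other nonconstant profiles. The values $w_k(0)$ increase with $k$, and they tend to infinity because $\nu$ is finite everywhere.

Finally, choose $a_-<w_k(0)<a_+$ arbitrarily close to $w_k(0)$. The relations $R(a_\pm)<\infty$, $\nu(a_-)=k-1$ and $\nu(a_+)=k$ persist under small changes of $p$. So $w_k(0)$ stays between $a_-$ and $a_+$. ∎

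### 2.2 Morse indices

**Proof of Theorem 1.2.** Let $w$ be any admissible profile. The function $w\varphi=\partial_aw$ is the solution of $A_w\psi=0$ that is regular at $r=0$. It is not in $H^1_\omega$, so $0$ is not an eigenvalue.

By Sturm's oscillation theorem [8, Chapter 14], the number of negative eigenvalues equals the number of zeros of this solution, which is $k$. The eigenfunction $\alpha w+rw_r=\alpha wz$ has $k-1$ zeros, so its eigenvalue $-1$ is $\lambda_k$. ∎

### 2.3 The first profile in all dimensions

**Proof of Theorem 1.3.** The spectral statement was proved in Subsection 2.2. The set $\mathcal O:=\{a>\kappa:\nu(a)\ge2\}$ is open, and it stays away from $\kappa$ by Lemma 2.3(b). At a boundary point of $\mathcal O$ we have $\nu\le1$, and $\nu$ is not locally constant. Hence every boundary point is a profile with $k=2$.

By Lemma 2.4, every profile with $k=2$ has $\mathcal O$ immediately to its right and the complement of $\mathcal O$ immediately to its left. So no component of $\mathcal O$ has a finite right endpoint, and there is at most one such profile.

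If $p<p_{JL}$, then $\mathcal O\ne\emptyset$ by Lemma 2.3(c), and its left endpoint is the required profile. If $p=p_{JL}$, some nonconstant profile exists [11]; see also [17, Section 1]. Either it has $k=2$, or it shows that $\mathcal O\neq\emptyset$. ∎

## 3 Hyperbolicity of Profiles

Throughout this section $w$ is a nonconstant profile.

### 3.1 Shooting curve

Define
$$\rho:=r^{N-2}e^{-r^2/4}w^2,\qquad H:=(2+\alpha)Z=pr^2w^{p-1},\qquad Y:=(1-z)H.$$
Then $\rho'/\rho=P+2\alpha z$, and $\rho\to0$ as $\tau\to\pm\infty$. Also $H=H_*$ exactly where $\xi=0$. Let
$$\mathcal Lg:=g''+(P+2\alpha z)g'+2Zg=\rho^{-1}(\rho g')'+2Zg.$$
Differentiating (2.1) with respect to $a$ and to $\tau$ gives
$$\mathcal L\varphi=0,\qquad \mathcal Lz=2\sigma z,\qquad \mathcal L\xi=-2Hz^2.\tag{3.1}$$
We also record
$$z'=(1-z)(\xi+\alpha z)-z(Z-\sigma),\qquad Y'=H\big(2z(1-z)-z'\big).\tag{3.2}$$

Parts (a) and (d) of Lemma 2.1 are essentially known; compare [1, 5, 14]. We include the short proofs.

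**Proof of Lemma 2.1.** (a) By convexity, $n(w):=w^p-\frac w{p-1}-(w-\kappa)$ is positive for $w\ne\kappa$. Put $\phi:=2N-r^2$ and $M:=\omega\big(\phi w_r-\phi_r(w-\kappa)\big)$. Then $M_r=-\omega\phi\,n(w)$ and $M(0)=M(\infty)=0$. Hence $M<0$ on $(0,\infty)$.

So $\phi w_r<0$ wherever $w=\kappa$. Since $w\to0$, there is no such point in $[\sqrt{2N},\infty)$. There is at most one in $(0,\sqrt{2N})$, and it is a downward crossing. The function $(\omega w_r)_r$ has the sign of $\kappa-w$ and has integral zero. Therefore it is first negative and then positive, which proves (a).

(b) By (2.2) there are finitely many laps. At a zero of $z$ we have $z'=\xi$. Thus $\xi$ has the sign of $z$ at the beginning of each lap and the opposite sign at its end. This also holds at $\tau=\pm\infty$, by $\xi(-\infty)=B$ and (2.2). Since $\xi'=-2zZ$, the function $\xi$ is strictly monotone on each lap.

(c) By (a), $Z/\sigma$ is strictly decreasing. Suppose that $z>0$, $z'\ge0$ and $Z\le\sigma$ at some point. By (3.1),
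$$(\rho z')'=2\rho z(\sigma-Z).\tag{3.3}$$
So $z$ increases from that point on, contradicting $z\to0$. Consequently $z''<0$ at every zero of $z'$ in a rising lap. On the first lap, $z'$ takes negative values arbitrarily close to $-\infty$, because $z<1=z(-\infty)$. Hence $z'<0$ on the whole first lap.

(d) Suppose that there is only one lap. Then $z$ is positive and decreasing. The function $Z-\sigma$ changes sign once, from positive to negative, at some $\tau_0$. Integrating
$$(\rho(1-z))'=\rho\big(Z-\sigma-\alpha(1-z)^2\big)$$
shows that $\int\rho(Z-\sigma)\,d\tau>0$. Together with (3.3) this gives the contradiction
$$0=\int\rho z(Z-\sigma)\,d\tau\ge z(\tau_0)\int\rho(Z-\sigma)\,d\tau>0.\qquad∎$$

For fixed $\tau$, the *shooting curve* is $a\mapsto(z,Z)$. Its tangent is $\alpha^{-1}(\varphi',2Z\varphi)$, while the velocity of the orbit is $(z',2zZ)$. Up to a positive factor, the determinant of these two vectors is the first of the Wronskians
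$$W:=\rho(\varphi z'-\varphi'z),\qquad Q:=\rho(\varphi'\xi-\varphi\xi'),\qquad D:=z'\xi-z\xi'=z'\xi+2Zz^2.$$
The functions $W$, $Q$ and $\rho D$ vanish at $\tau=-\infty$. By (3.1),
$$W'=2\sigma\rho\varphi z,\qquad Q'=2H\rho\varphi z^2,\qquad(\rho D)'=2\rho z(\sigma\xi+Hz^2),\qquad Qz+W\xi=\rho\varphi D.\tag{3.4}$$
For $J\in\mathbb R$ define
$$q(J):=\Big(\xi-\frac b2z\Big)^2+(J-h)z^2=(\xi-Bz)(\xi+\alpha z)+Jz^2.\tag{3.5}$$
The two forms agree because $h=b^2/4+\alpha B$. By (2.1), $D=q(H)+\sigma z\xi$.

From now on $w$ is admissible. Then $h\le H_*$ by (1.3). In case (I) we also have
$$\alpha<1,\qquad B\le2-\alpha,\qquad h\le H_*/3.\tag{3.6}$$
Indeed, $H_*>5/4$ for $N=3$, and $H_*=4-\alpha^2>3$ for $N=4$.

**Lemma 3.1. Orientation.** *We have $D>0$ on $\mathbb R$.*

**Proof.** At zeros of $z$ we have $D=\xi^2>0$. There are four other cases.

- If $z>0$ and $\xi\ge0$, we are in the initial part of a rising lap. There $\rho D$ increases strictly from a nonnegative value, by (3.4).
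- If $z<0$ and $\xi\ge0$, we are in the final part of a falling lap. There $\rho D$ decreases strictly to a nonnegative value.
- If $z<0$ and $\xi<0$, then $H>H_*\ge h$. So $D=q(H)+\sigma z\xi>0$.
- If $z>0$ and $\xi<0$, the claim is clear when $z'\le0$. By Lemma 2.1(c), $z'>0$ occurs only in case (I), and then $0<z'<\xi+\alpha z$ by (3.2). Hence $z'|\xi|\le\alpha^2z^2<2Zz^2$, since $Z>B>\alpha>\alpha^2$. ∎

### 3.2 Monotonicity

Where $W>0$, put
$$f:=\sigma Q/W,\qquad J:=H-f.$$
The identities (3.4) give
$$\frac{W'}W=\frac{2z(fz+\sigma\xi)}{D},\qquad f'=2f+(Hz-f)\frac{W'}{W}.$$
Now $H'=2zH$, $Hz-f=J-Y$, and $D-fz^2-\sigma z\xi=q(J)$. Therefore
$$D\,J'=2\,(J-Y)\,q(J).\tag{3.7}$$
We call a $C^1$ function $\bar J$ a *barrier* on an interval if $D\bar J'\ge2(\bar J-Y)q(\bar J)$ there.

**Lemma 3.2. Comparison.** *Let $\bar J$ be a barrier on $[\tau_0,\tau_1]$. If $W>0$ and $J<\bar J$ at $\tau_0$, then both inequalities hold on $[\tau_0,\tau_1]$.*

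**Proof.** As long as $W>0$, the comparison principle for the scalar equation (3.7) gives $J<\bar J$. Consequently
$$W'/W\ge2z\big((H-\bar J)z+\sigma\xi\big)/D.$$
The right-hand side is bounded, so $W$ cannot reach zero. ∎

The following barriers are immediate from (3.5) and $D=q(H)+\sigma z\xi$.

- **(B1)** $\bar J=Y$, where $Y'\ge0$.
- **(B2)** A constant $c\ge h$, where $Y\ge c$.
- **(B3)** A constant $c\ge0$, where $Y\ge c$ and $\xi\ge Bz\ge0$.
- **(B4)** $\bar J=H$, where $\xi\ge0$.

We need one more barrier, for the descent below $w_*$.

**Lemma 3.3. Descent.** *In case (I), let $E:=D+\alpha z^2\xi$ and $\bar f:=2HD/(3E)$. Then $\bar J:=H-\bar f$ is a barrier where $z\le0\le\xi$. It equals $H/3$ when $z=0$ or $\xi=0$.*

**Proof.** In this region $E\ge D>0$. The last claim is clear. The barrier inequality is equivalent to $S\ge0$, where
$$S:=2+\frac{2z(Hz-\bar f)(\bar fz+\sigma\xi)}{\bar fD}-\frac{\bar f'}{\bar f}.$$
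By (3.4),
$$\frac{\bar f'}{\bar f}=2z-P-2\alpha z+\frac{2z(\sigma\xi+Hz^2)}D-\frac{E'}E.$$
Substituting this gives
$$ES=E'+\big(2+P-2(1-\alpha)z\big)E-\frac43Hz^2-4\sigma z\xi\frac ED+3\sigma z^2\xi\frac{E^2}{D^2}.$$
The last two terms do not increase if we replace $E/D$ by $1$. Moreover, by (2.1),
$$E=\xi^2-Pz\xi+2Zz^2,\qquad E'=-PD+2\sigma z\xi+4(1-\alpha)Zz^3.$$
Collecting terms, we obtain
$$ES\ge2\big(1-(1-\alpha)z\big)\xi^2-2bz\xi+\frac43(1-\alpha)Zz^2+\big((2-\alpha)b+(1+\alpha)\sigma\big)z^2\xi.$$
Every term is nonnegative, because $\alpha<1$ and $z\le0\le\xi$. ∎

Finally, define
$$K:=Q-\frac{Hz}{\sigma}W.$$
Where $W>0$ we have $K=(Y-J)W/\sigma$. Since $(Hz/\sigma)'=-Y'/\sigma$, the identities (3.4) give
$$K'=Y'W/\sigma.\tag{3.8}$$

**Proposition 3.4. Monotonicity.** *We have $W>0$ on $\mathbb R$. If $k$ is odd, then $K>0$ and $Y'>0$ for all large $\tau$. If $k$ is even, then $Q>0$ for all large $\tau$.*

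**Proof.** Put $J_0:=H_*/3$ in case (I), and $J_0:=H_*$ otherwise. Then $h\le J_0\le H_*$. Call a point $\tau_1$ of a rising lap *good* if $Y'>0$ on the remainder of the lap, and if
$$W>0,\qquad J<\min\{Y,J_0\}\qquad\text{at }\tau_1.$$

On the first lap $z'<0$, so $Y'>0$ by (3.2). Near $\tau=-\infty$ we have $\varphi z>0$, and hence $W>0$. Since $H/\sigma$ is bounded, $K(-\infty)=0$. Thus (3.8) gives $K>0$, that is, $J<Y$. Also $Y(-\infty)=0$. So all sufficiently negative $\tau$ are good.

We now start from a good point $\tau_1$. We show that $W$ stays positive up to a good point of the next rising lap, or else up to $\tau=\infty$. Each step uses Lemma 3.2.

*Step 1: the remainder of the rising lap.* Barrier (B1) gives $W>0$ and $J<Y$ on the rest of the lap. If this is the last lap, then $k$ is odd and we are done.

Otherwise $Y=H>H_*\ge J_0$ at the end of the lap. At the first point $\tau\ge\tau_1$ with $Y\ge J_0$ we have $J<J_0$. From there on $Y\geq J_0$, so (B2) gives $J<J_0$ at the end of the lap.

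*Step 2: the falling lap, up to the zero of $\xi$.* Here $Y\ge H\ge H_*\ge J_0$. So (B2) gives $W>0$ and $J<J_0$ up to and including the zero of $\xi$.

*Step 3: the remainder of the falling lap.* Suppose first that this is the last lap, so that $k$ is even. At the zero of $\xi$ we have $J<J_0\le H$. Barrier (B4) then gives $W>0$ and $f>0$ for all later $\tau$. Hence $Q>0$, and we are done. In particular, the proof ends here in case (II).

Otherwise we are in case (I), and $J<H/3$ at the zero of $\xi$. Let $\tau_m$ be the end of the lap, and put $H_m:=H(\tau_m)$. Lemma 3.3 gives $W>0$ up to $\tau_m$, and
$$J(\tau_m)<H_m/3<H_*/3=J_0.\tag{3.9}$$

*Step 4: the beginning of the next rising lap.* At $\tau_m$ we have $Y'=-H\xi<0$. By Lemma 2.1(c) and (3.2), $z$ has a single maximum on this lap, and $Y'>0$ from that maximum on. So there is a last point $\tau_2$ of the lap with $Y'\le0$. We have $z'>0$ on $[\tau_m,\tau_2]$, and $z'=2z(1-z)$ at $\tau_2$. By Lemma 2.1(c) and (3.2),
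$$z'\le(1-z)(\xi+\alpha z)\qquad\text{on }[\tau_m,\tau_2].\tag{3.10}$$

At $\tau_2$, inequality (3.10) gives $\xi\ge(2-\alpha)z\ge Bz$, by (3.6). On $[\tau_m,\tau_2]$ the function $\xi$ decreases and $z$ increases. So $\xi\ge Bz\ge0$ on the whole interval.

Next, $\xi+\alpha z<B+\alpha\le2$. So (3.10) gives $z'\le2(1-z)$, and therefore
$$(\log Y)'=2z-\frac{z'}{1-z}\ge\frac{zz'-z'}{1-z}=-z'.$$
Since $Y(\tau_m)=H_m$, this yields $Y\ge H_me^{-z}>H_m/3$ on $[\tau_m,\tau_2]$.

Thus (B3) applies with $c=H_m/3$. By (3.9), $W>0$ and $J<H_m/3$ on $[\tau_m,\tau_2]$. As $H_m/3<\min\{Y,J_0\}$ at $\tau_2$, this point is good.

Induction over the finitely many laps completes the proof. ∎

### 3.3 Hyperbolicity: transversality at infinity

**Proof of Lemma 2.2.** We have $(\varphi/z)'=-W/(\rho z^2)<0$ on each lap, and $\varphi z'>0$ at each zero of $z$. Hence $\varphi/z$ is positive at the beginning of every lap, and it tends to $-\infty$ at every finite right endpoint. So $\varphi$ has exactly one zero in each of the first $k-1$ laps, and at most one in the last.

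We claim that
$$\liminf_{\tau\to\infty}\rho\,(|\varphi|+|\varphi'|)>0.\tag{3.11}$$
The functions $W$, $Q$ and $K$ are combinations of $\rho\varphi$ and $\rho\varphi'$ with bounded coefficients. If (3.11) fails, all three tend to zero along a sequence $\tau\to\infty$.

- If $k$ is odd, this is impossible: $K$ is eventually positive and increasing, by Proposition 3.4 and (3.8).
- If $k$ is even, then $W'=2\sigma\rho\varphi z$ eventually has one sign. This sign must be negative, because $W>0$ tends to zero along the sequence. Since $z<0$, we get $\varphi>0$. Then $Q$ is eventually positive and increasing by (3.4), which is again impossible.

This proves (3.11). If $w\varphi$ belonged to $H^1_\omega$, then $\rho(\varphi^2+\varphi'^2)$ would be integrable near $\tau=\infty$. As $\rho\to0$, this contradicts (3.11).

It remains to prove (2.3). For large $\tau$ the quotient $\mu:=\varphi'/\varphi$ is defined and satisfies
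$$\mu'=-\mu^2+(\sigma-b-2\alpha z)\mu-2Z.$$
For large $\tau$ the right-hand side is positive at $\mu=1$. So either $\mu>1$ eventually, or $\mu\le1$ eventually.

Suppose that $\mu\le1$ eventually. Then $|\varphi|\le Cr$, so $\rho\varphi\to0$ and $(\rho\varphi')'=-2Z\rho\varphi$ is integrable. Thus $\rho\varphi'$ converges. Its limit is zero, since otherwise $\varphi$ would grow faster than any power of $r$. This contradicts (3.11). Hence $\mu>1$ eventually.

Since $z\to0$, there are arbitrarily large $\tau$ with $z'/z<0$. At such points,
$$0<W=\rho\varphi z\,(z'/z-\mu)$$
forces $\varphi z<0$. So $\varphi$ has a zero in the last lap as well, and its final sign is $(-1)^k$. Together with $\mu>1$, this is (2.3). ∎

**Remark.** The restriction $N\le4$ enters only through (3.6). It is needed only to return from below $w_*$ to a new rising lap, which never happens for $k=2$. We do not know whether Theorems 1.1 and 1.2 hold for $N\ge5$ and $p_S<p<p_{JL}$. By Section 2, they would follow from the conclusion of Lemma 2.2 for all nonconstant profiles.

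## References

[1] J. Bebernes and D. Eberly. A description of self-similar blow-up for dimensions $n\ge3$. *Ann. Inst. H. Poincaré Anal. Non Linéaire* **5** (1988).

[2] C. J. Budd and Y.-W. Qi. The existence of bounded solutions of a semilinear elliptic equation. *J. Differential Equations* **82** (1989).

[3] C. Collot, P. Raphaël and J. Szeftel. On the stability of type I blow up for the energy super critical heat equation. *Mem. Amer. Math. Soc.* **260** (2019); arXiv:1605.07337.

[4] J.-Y. Dai and P. Lappicy. Ginzburg–Landau patterns in circular and spherical geometries: vortices, spirals and attractors. *SIAM J. Appl. Dyn. Syst.* **20** (2021).

[5] M. Fila and A. Pulkkinen. Backward selfsimilar solutions of supercritical parabolic equations. *Appl. Math. Lett.* **22** (2009).

[6] Y. Giga and R. V. Kohn. Asymptotically self-similar blow-up of semilinear heat equations. *Comm. Pure Appl. Math.* **38** (1985).

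[7] H. Grosse and A. Martin. *Particle Physics and the Schrödinger Equation.* Cambridge University Press (1997).

[8] J. Weidmann. *Spectral Theory of Ordinary Differential Operators.* Lecture Notes in Math. 1258, Springer (1987).

[9] D. D. Joseph and T. S. Lundgren. Quasilinear Dirichlet problems driven by positive sources. *Arch. Rational Mech. Anal.* **49** (1973).

[10] L. A. Lepin. Countable spectrum of the eigenfunctions of the nonlinear heat equation with distributed parameters. *Differential Equations* **24** (1988).

[11] L. A. Lepin. Self-similar solutions of a semilinear heat equation. *Mat. Model.* **2** (1990).

[12] H. Matano and F. Merle. Classification of type I and type II behaviors for a supercritical nonlinear heat equation. *J. Funct. Anal.* **256** (2009).

[13] J. Matos. Convergence of blow-up solutions of nonlinear heat equations in the supercritical case. *Proc. Roy. Soc. Edinburgh Sect. A* **129** (1999).

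[14] N. Mizoguchi. Nonexistence of backward self-similar blowup solutions to a supercritical semilinear heat equation. *J. Funct. Anal.* **257** (2009).

[15] Y. Naito and T. Senba. Existence of peaking solutions for semilinear heat equations with blow-up profile above the singular steady state. *Nonlinear Anal.* **181** (2019).

[16] P. Plecháč and V. Šverák. Singular and regular solutions of a nonlinear parabolic system. *Nonlinearity* **16** (2003).

[17] P. Poláčik and P. Quittner. On the multiplicity of self-similar solutions of the semilinear heat equation. *Nonlinear Anal.* **191** (2020); arXiv:1906.11159.

[18] P. Quittner and Ph. Souplet. *Superlinear Parabolic Problems.* 2nd ed., Birkhäuser (2019).

[19] W. C. Troy. The existence of bounded solutions of a semilinear heat equation. *SIAM J. Math. Anal.* **18** (1987).
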